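\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator\per{per}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\cyc{cyc}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Long-range permutations]{Long cycles of long-range random permutations of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random permutations of $[n]^d$ in which each jump has a polynomially decaying weight and each cycle has weight $\theta$. For every $\theta>0$, under a summability condition of Dyson's type, we prove that at low temperature most points lie in macroscopic cycles, whose relative lengths converge to the Poisson--Dirichlet$(\theta)$ distribution. No reflection positivity or symmetry is needed. For $d=1$ the condition is transience of the underlying random walk, and it is necessary for convex weights and $\theta\ge1$. Weights with a finite first moment give regenerative permutations instead.
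\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

A spatial random permutation is a random permutation of a set of points in which long jumps are penalized. Such models appear in several fields:
\begin{itemize}
\item quantum physics, where long cycles are Feynman's signature of superfluidity \cite{Feynman,Kikuchi};
\item statistics, where they describe rankings close to a reference order \cite{Mallows};
\item combinatorics, where they are the terms of a permanent, or the loops of two superposed dimer coverings \cite{KTW}.
\end{itemize}

The two main problems are $(i)$ to decide whether long cycles occur, and $(ii)$ to find the distribution of their lengths. The following is known.
\begin{enumerate}[$(i)$]
\item On a lattice, cycles are finite at high temperature \cite{Betz,AFGL}. On $\ZZ$ with a convex energy, Biskup and Richthammer \cite{BR} showed that infinite cycles are present only when a flow is imposed. At low temperature, macroscopic cycles have been obtained by reflection positivity, for nearest neighbour jumps in dimension $d\ge3$ by Quitmann and Taggi \cite{QT}, and for long-range jumps by Klippel, Taggi and Wu \cite{KTW}. These results on cycles require bipartite jumps and no cycle weight. For non-bipartite reflection positive weights, \cite{KTW} proves long-range order of a two-point function. For the interchange process, infinite cycles were found by Elboim and Sly \cite{ES} for $d\ge5$, and by Klippel \cite{Klippel}, using methods of \cite{OpenAI}, for $d\ge3$.
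\item If each cycle has weight $\theta$, the long cycles are expected to follow the Poisson--Dirichlet law PD$(\theta)$, that is, the ranked GEM$(\theta)$ law \cite{GUW,GLU}. This was proved by Betz and Ueltschi \cite{BU} when the positions of the points are averaged out, which makes the model solvable. For the interchange process, with $\theta=1$, it is due to Schramm \cite{Schramm} on the complete graph and to Klippel \cite{Klippel} on the torus.
\end{enumerate}

Our starting point is the work of Pitman and Tang \cite{PT}. They take as the basic question about a random permutation of integers whether all its orbits are finite, and they answer it for permutations with a renewal structure. A permutation of $\mathbb N_+$ {\em splits} at $k$ if it maps $[k]:=\{1,\ldots,k\}$ onto itself. Its restrictions to the intervals between successive splitting times are its {\em components}. If these are independent and identically distributed with finite mean length, the permutation is {\em strictly regenerative} and {\em positive recurrent} in the sense of \cite{PT}. The limiting Mallows permutation is an example. Here we show that when the jumps have heavy enough tails, regeneration gives way to a phase with long cycles, and we solve both problems above in that phase, apart from the exact value of the density of long cycles.

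Fix $d\ge1$ and $\theta>0$, and let $|\cdot|$ be the sup norm. For a finite set $V\subset\ZZ^d$ and weights $w(x,y)\ge 0$, let $\Pi$ be the random permutation of $V$ with
\begin{equation}\label{model}
\PP_V(\Pi=\pi):=\frac1{Z_V}\,\theta^{\cyc(\pi)}\prod_{x\in V}w(x,\pi_x),
\end{equation}
where $\cyc(\pi)$ is the number of cycles. Unless indicated otherwise, $V=\Lambda_n:=[n]^d$ and $N:=n^d$. Let $O_n$ be an independent uniform point of $\Lambda_n$, and extend $\Pi$ by the identity outside $\Lambda_n$. A subsequential limit in distribution of $(\Pi_{O_n+z}-O_n;\,z\in\ZZ^d)$ is called a {\em stationary limit}. Lemma \ref{tight} shows that, for the weights below, stationary limits exist and are stationary random permutations of $\ZZ^d$.

\begin{definition}\label{profile}
{\em A {\em profile} is a function $\Phi:[0,\infty)\to(0,1]$, equal to $1$ on $[0,1]$, such that on $[1,\infty)$ the function $t^{2d}\Phi(t)$ is non-decreasing and $t^{d+\delta}\Phi(t)$ is non-increasing for some $0<\delta\le1$. Given $A\ge1$, the weights $w$ have {\em range} $W\in\mathbb N_+$ if
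\begin{equation}\label{range}
A^{-1}\Phi(|x-y|/W)\le w(x,y)\le\Phi(|x-y|/W)\quad\mbox{for all }x,y.
\end{equation}}
\end{definition}

A large range corresponds to a low temperature. The weights need not be symmetric or translation invariant. Our main result is the following.

\begin{theorem}\label{main}
Let $\theta>0$, $A\ge1$, and let $\Phi$ be a profile with
\begin{equation}\label{dyson}
\int_1^\infty\frac{dt}{t^{2d+1}\Phi(t)}<\infty.
\end{equation}
There are $W_0$ and $C$, depending only on $d,\theta,A,\Phi$, such that the following holds for all weights of range $W\ge W_0$. Let $r_n\to\infty$ with $r_n/N\to0$. Let $\ell_1\ge\ell_2\ge\cdots$ be the lengths of the cycles of $\Pi$ longer than $r_n$, and let $S_n$ be their sum. Then as $n\to\infty$:
\begin{enumerate}[$(i)$]
\item $\PP\big(S_n\ge(1-CW^{-d})N\big)\to1$.
\item The sequence $(\ell_1/S_n,\ell_2/S_n,\ldots)$ converges in distribution in $\ell^1$ to {\em PD}$(\theta)$.
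\item In every stationary limit, the orbit of the origin is infinite with probability at least $1-CW^{-d}$.
\end{enumerate}
\end{theorem}

The theorem applies to $w(x,y)=(1+|x-y|/W)^{-s}$ for $d<s<2d$. To our knowledge, for the model \eqref{model} it gives the first proof of macroscopic cycles for non-bipartite weights or for $\theta\ne1$, and the first Poisson--Dirichlet limit, in the regime of fixed summable weights. The next result goes in the opposite direction.

\begin{theorem}\label{converse}
Let $\theta\ge1$ and $w(x,y)=p(x-y)$, where $p$ is a symmetric probability distribution on $\ZZ^d$ with characteristic function $\widehat p$.
\begin{enumerate}[$(i)$]
\item If $d=1$, $p(0)>0$ and $\sum_x|x|p(x)<\infty$, then $\Pi$ converges in finite-dimensional distributions to a positive recurrent, strictly regenerative permutation of $\mathbb N_+$.
\item If $\widehat p>0$ and the random walk with step distribution $p$ is recurrent, then the longest cycle of $\Pi$ has length $o(N)$ in probability.
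\item If $d=1$, $\widehat p>0$ and $p(x)=O(x^{-2})$, then every stationary limit has only finite cycles.
\end{enumerate}
\end{theorem}

For $\theta=1$ and bipartite jumps with fixed points allowed, absence of long-range order under the assumptions of $(i)$ was proved in \cite{KTW}. On the integers, the two theorems fit together exactly.

\begin{corollary}\label{dichotomy}
Let $d=1$ and $\theta\ge1$. Let $w(x,y)=F(|x-y|/W)$, where $F$ is strictly convex and $\Phi/A\le F\le\Phi$ for some profile $\Phi$. Consider the random walk with step distribution proportional to $w(0,\cdot)$. If it is transient, the conclusions of Theorem \ref{main} hold for all large $W$. If it is recurrent, the longest cycle has length $o(n)$ in probability for every $W$.
\end{corollary}

For $\theta\ge1$ and the weights $(1+|x-y|/W)^{-s}$ on the integers, the question of Pitman and Tang is thus answered as follows:
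\begin{itemize}
\item if $s>2$, the limit is regenerative for every $W$;
\item if $s=2$, all cycles are finite for every $W$;
\item if $1<s<2$ and $W$ is large, there are infinite cycles, and PD$(\theta)$ appears in finite volume.
\end{itemize}
We do not prove that $S_n/N$ converges, we have no converse for $\theta<1$, and Theorem \ref{main} does not cover short-range weights in dimension $d\ge3$.

The main difficulty is to show that long jumps occur with a probability comparable to their weight. In a permutation with short cycles they come in pairs, and are much rarer than that. We use an induction over dyadic cubes. This scheme and the condition \eqref{dyson} go back to Dyson's work on ferromagnets \cite{Dyson}; see also Kunz and Pfister \cite{KP}. Those arguments rely on correlation inequalities, which are not available here. They are replaced by Lemma \ref{step}, which comes from an Ewens permutation hidden in \eqref{model} and holds for all $\theta>0$ and all boundary conditions. The last step, from a random rearrangement of short arcs to the Poisson--Dirichlet law, follows the same plan as \cite{Klippel}.

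\bigskip
{\bf Organization of the paper:}
\begin{itemize}
\item Section \ref{s2} introduces marks and proves the basic inequality.
\item Section \ref{s3} iterates this inequality over cubes.
\item Section \ref{s4} shows that long paths without marks are unlikely.
\item Section \ref{s5} proves Theorem \ref{main}.
\item Sections \ref{s6} and \ref{s7} prove Theorem \ref{converse} and Corollary \ref{dichotomy}.
\end{itemize}

\section{Marked permutations}\label{s2}

In this section $V$ is any finite set and the weights are positive. A {\em jump} is a pair $(x,\Pi_x)$, with {\em source} $x$ and {\em target} $\Pi_x$. It is {\em inside} a set if both of these belong to the set.

A {\em boundary condition} for $B\subseteq V$ is a subset $\omega$ of the graph of a permutation of $V$, such that all sources and all targets not used by $\omega$ lie in $B$. Let $S\subseteq B$ be the set of unused sources. Let $\PP_w^\omega$ be the law on permutations containing $\omega$ which is proportional to $\theta^{\cyc(\pi)}\prod_{x\in S}w(x,\pi_x)$. It involves only the weights on $B\times B$. Jumps with source in $S$ are called {\em free}. Define
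\[
e(\omega):=|B|-|S|\quad\mbox{and}\quad M:=\sum_{x\in S}\frac1{w(x,\Pi_x)}.
\]
We call $e(\omega)$ the {\em deficiency}. The mean of $M$ is the sum of $\PP(\Pi_x=y)/w(x,y)$ over unused sources $x$ and targets $y$, so a lower bound of order $|B|^2$ expresses the presence of long jumps.

Let $0\le v<w$ and $w':=w-v$. Given $\Pi$, {\em mark} each free jump independently with probability $(v/w)(x,\Pi_x)$. We say that a source or target is marked if its jump is. The probability of a marked permutation $\xi$ is proportional to
\begin{equation}\label{joint}
\theta^{\cyc(\pi)}\prod_{x\in S\text{ marked}}v(x,\pi_x)\prod_{x\in S\text{ unmarked}}w'(x,\pi_x).
\end{equation}
Let $m$ be the number of marked jumps. Deleting them leaves some cycles and $m$ {\em arcs}. Each arc leads from a marked target to a marked source, and may be a single point. The marked jumps define a permutation $\sigma$ of the arcs.

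\begin{lemma}\label{marks}
\begin{enumerate}[$(i)$]
\item Given the marked jumps, $\Pi$ has law $\PP^{\omega'}_{w'}$, where $\omega'$ consists of $\omega$ and the marked jumps.
\item Let $\xi^x$ be $\xi$ with a mark added at $x$. For every $g\ge0$,
\[
\EE\sum_{x\in S\text{ \em unmarked}}\frac{v}{w'}(x,\Pi_x)\,g(x,\xi^x)=\EE\sum_{x\text{ \em marked}}g(x,\xi).
\]
\item If $v$ is constant, then given the unmarked jumps, $\sigma$ has the Ewens$(\theta)$ distribution, proportional to $\theta^{\cyc(\sigma)}$. In particular, it maps a given arc to itself with probability $\theta/(m+\theta-1)$, and to another given arc with probability $1/(m+\theta-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements are read from \eqref{joint}. For $(iii)$, note that $\cyc(\Pi)-\cyc(\sigma)$ is determined by the unmarked jumps.
\end{proof}

Now partition $B$ into $B_1,\ldots,B_q$, and let $v$ be a constant $\kappa>0$. Let $\mathcal H$ be the $\sigma$-field generated by the marked jumps and by the free jumps between different parts. Let $M_i$ be the sum of $1/w'$ over the unmarked free jumps inside $B_i$. The next lemma says that $\sqrt M$ is almost superadditive.

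\begin{lemma}\label{step}
There is $C_0=C_0(\theta,q)$ with the following property. If $X_i\ge0$ are $\mathcal H$-measurable and $X_i^2\le\EE(M_i\,|\,\mathcal H)$, then
\[
\EE M\ge\EE\,(X_1+\cdots+X_q)^2-C_0/\kappa .
\]
\end{lemma}

\begin{proof}
Let $s_i$ and $t_i$ be the numbers of marked sources and of marked targets in $B_i$, and put $z_i:=(s_i+t_i)/2$. Then $\sum_iz_i=m$. Let $m_i$ be the number of marked jumps inside $B_i$. By Lemma \ref{marks}$(iii)$, on $\{m\ge1\}$,
\[
\EE(m_i\,|\,\mbox{unmarked jumps})\le\frac{s_it_i+\theta\min(s_i,t_i)}{m+\theta-1}\le\frac{z_i(z_i+\theta)}{m+\theta-1}.
\]
Marking a jump inside $B_i$ raises both $m$ and $z_i$ by one. So Lemma \ref{marks}$(ii)$, with $g=(m+q-1)/z_i$ for marked jumps inside $B_i$ and $g=0$ otherwise, gives
\[
\kappa\,\EE\left[M_i\,\frac{m+q}{z_i+1}\right]=\EE\left[m_i\,\frac{m+q-1}{z_i};\,z_i>0\right]\le\EE\left[\frac{(z_i+\theta)(m+q-1)}{m+\theta-1};\,m\ge1\right].
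\]
On the left we may replace $M_i$ by $X_i^2$, because $m$ and $z_i$ are $\mathcal H$-measurable. Sum over $i$. Since $\sum_i(z_i+1)=m+q$, the Cauchy--Schwarz inequality shows that the left side is at least $\kappa\,\EE(\sum_iX_i)^2$. The right side is at most $\EE m+C_0$, where
\[
C_0:=\sup_{j\ge1}\left(\frac{(j+q\theta)(j+q-1)}{j+\theta-1}-j\right)<\infty.
\]
Finally, $\EE m=\kappa\,\EE M$ by the definition of the marks.
\end{proof}

\section{Permutations of a cube}\label{s3}

This section proves a lower bound on $\EE M$ which is uniform over boundary conditions. Through Section \ref{s5} we work under the assumptions of Theorem \ref{main}. Constants depend only on $d,\theta,A,\Phi$, and $W_0$ may be increased as needed. Put
\[
L_k:=2^kW,\qquad\Phi_k:=\Phi(2^k),\qquad\gamma_k:=W^d4^{dk}\Phi_k,\qquad\beta:=\frac{\delta}{2d+4}.
\]
A {\em $k$-cube} is a translate of $[L_k]^d$. By Definition \ref{profile}, $\Phi$ is non-increasing, $\Phi_{k+1}\le\Phi_k/2$, and
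\begin{equation}\label{scaling}
\Phi(t)\le t^{-d-\delta},\qquad\Phi(\lambda t)\ge\lambda^{-2d}\Phi(t)\qquad\mbox{for }t>0,\ \lambda\ge1.
\end{equation}
The sequence $\gamma_k$ is non-decreasing, and \eqref{dyson} says that $\sum_{k\ge0}1/\gamma_k=\Sigma W^{-d}$ for a finite constant $\Sigma$. Consequently
\begin{equation}\label{gamma}
W^d\max\big(1,(k+1)/\Sigma\big)\le\gamma_k\le2^{-\delta k}L_k^d.
\end{equation}

Let $\kappa_j:=\Phi_j/(8A)$. Call weights on a $k$-cube $B$ {\em admissible} if
\[
\frac1{2A}\Phi(|x-y|/W)-\sum_{j>k}\kappa_j\le w(x,y)\le\Phi(|x-y|/W)\quad\mbox{for }x,y\in B.
\]
We have $\sum_{j\ge k}\kappa_j\le\Phi_k/(4A)$, and $\Phi(|x-y|/W)\ge\Phi_k$ on $B\times B$. So admissible weights exceed $\kappa_k$. Moreover, $w-\kappa_k$ is admissible on each of the $2^d$ cubes of side $L_{k-1}$ which partition $B$.

\begin{proposition}\label{cube}
There is a constant $k_0$ such that, with $\alpha:=L_{k_0}^{-d}$, the following holds for $W\ge W_0$. For all $k\ge0$, all admissible weights on a $k$-cube $B\subseteq V$, and all boundary conditions $\omega$ for $B$,
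\[
\EE^\omega_wM\ge\alpha\left(|B|/2-2^{\beta k}e(\omega)\right)_+^2.
\]
\end{proposition}

\begin{proof}
Let $\eta_k:=(2d+2)2^{-\beta k}$, and choose $k_0$ with $\sum_{k>k_0}\eta_k\le1/4$. With $C_0=C_0(\theta,2^d)$, let
\[
\varepsilon_k:=\frac{C_0}{\alpha\kappa_kL_k^{2d}}=\frac{8AC_02^{dk_0}}{\gamma_k},\qquad b:=\frac{1-2^{-\beta}}2.
\]
Choose $W_0$ so that $\sum_k\varepsilon_k\le b/4$. Define $a_k:=1$ for $k\le k_0$, and $a_k:=a_{k-1}-\eta_k-\varepsilon_k/b$ for $k>k_0$. Then $1/2\le a_k\le1$. We prove by induction that, with $e=e(\omega)$,
\begin{equation}\label{ind}
\EE^\omega_wM\ge\alpha\left(a_k|B|-2^{\beta k}e\right)_+^2.
\end{equation}
For $k\le k_0$ this holds because $w\le1$ gives $M\ge|S|\ge\alpha|S|^2$.

Let $k>k_0$, and put $y:=2^{\beta k}e/|B|$. We may assume $y<a_k$ and $\EE M\le\alpha|B|^2$, since otherwise there is nothing to prove. In particular, $\EE M\le2^{dk}|B|$.

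Partition $B$ into $(k-1)$-cubes $B_i$, and mark with $\kappa=\kappa_k$. Condition on $\mathcal H$ and on the jumps inside the other parts. Then the unmarked free jumps inside $B_i$ follow the model with the admissible weights $w-\kappa_k$ and a boundary condition for $B_i$. Its deficiency $e_i$ is $\mathcal H$-measurable. By induction, Lemma \ref{step} applies with
\[
X_i=\sqrt\alpha\,\big(a_{k-1}|B_i|-2^{\beta(k-1)}e_i\big)_+.
\]
Let $J$ be the number of free jumps between different parts. Then $\sum_ie_i\le e+m+J$, and Jensen's inequality gives
\begin{equation}\label{rec}
\frac{\EE M}{\alpha|B|^2}\ge\left(a_{k-1}-2^{-\beta}y-2^{\beta k}\,\frac{\EE(m+J)}{|B|}\right)_+^2-\varepsilon_k.
\end{equation}

By \eqref{scaling}, $\EE m=\kappa_k\EE M\le2^{-\delta k}|B|$. To bound $J$, let $r:=2^{-2\beta k}L_k$. A jump of length at most $r$ between different parts starts within distance $r$ of one of $d$ hyperplanes, so there are at most $2drL_k^{d-1}$ of them. Each longer jump contributes at least $1/\Phi(r/W)$ to $M$. Hence
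\[
\EE J\le2d\,2^{-2\beta k}|B|+2^{-(d+\delta)(1-2\beta)k}\,2^{dk}|B|\le(2d+1)2^{-2\beta k}|B|,
\]
by the choice of $\beta$. Thus $2^{\beta k}\EE(m+J)\le\eta_k|B|$. The right side of \eqref{rec} is therefore at least $(t+\varepsilon_k/b)^2-\varepsilon_k$, where $t:=a_k-2^{-\beta}y$. Since $y<a_k$, we have $t\ge a_k(1-2^{-\beta})\ge b$. So the right side is at least $t^2\ge(a_k-y)^2$, which is \eqref{ind}.
\end{proof}

The growing factor $2^{\beta k}$ is what keeps $t$ away from $0$. It makes the loss at level $k$ of order $1/\gamma_k$ rather than $1/\sqrt{\gamma_k}$, and this is why \eqref{dyson} suffices.

\section{Unmarked paths}\label{s4}

In this section we return to $\PP_V$, with weights satisfying \eqref{range}. For $k\ge0$, the {\em $k$-marks} are the marks defined by
\[
v_k(x,y):=\frac1{2A}\,\Phi\left(\frac{\max(|x-y|,2L_k)}W\right).
\]
Then $w'=w-v_k\ge\Phi(|x-y|/W)/(2A)$, so $w'$ is admissible on every cube. Let $m(B)$ be the number of marked sources in $B$.

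\begin{lemma}\label{many}
There is a constant $c>0$ such that for the $k$-marks and every $k$-cube $B\subseteq V$,
\[
\PP_V(m(B)\le c\gamma_k)\le4\cdot2^{-c\gamma_k}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the sum of $v_k/w'$ over the unmarked jumps with source in $B$. By Lemma \ref{marks}$(ii)$,
\begin{equation}\label{birth}
(j+1)\,\PP(m(B)=j+1)=\EE[H;\,m(B)=j].
\end{equation}
Let $\mathcal G$ be generated by the marked jumps and the jumps which are not inside $B$. These form a boundary condition for $B$. Its deficiency $e$ equals $m(B)$ plus the number of unmarked jumps from $B$ to its complement. We claim that for a constant $0<c_1\le1/8$,
\begin{equation}\label{rate}
\EE(H\,|\,\mathcal G)\ge c_1\gamma_k\quad\mbox{on }\{m(B)\le\gamma_k/8\}.
\end{equation}

If $e\le2^{-\beta k}|B|/4$, apply Proposition \ref{cube} to $w'$. Since $v_k=\Phi_{k+1}/(2A)$ on $B\times B$, it gives $\EE(H\,|\,\mathcal G)\ge\Phi_{k+1}\alpha|B|^2/(32A)$. This is at least a constant times $\gamma_k$.

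Otherwise, by \eqref{gamma}, at least $2^{-\beta k}|B|/8$ unmarked jumps leave $B$. Put $r:=2^{-\beta k}L_k/(32d)$. At most $2drL_k^{d-1}=2^{-\beta k}|B|/16$ of them have length at most $r$. By \eqref{scaling}, each of the others has $v_k/w'\ge(2A)^{-1}(r/(2L_k))^{2d}$. So $H$ is at least a constant times $2^{-(2d+1)\beta k}|B|$, and this last quantity is at least $\gamma_k$ by \eqref{gamma}. This proves \eqref{rate}.

With $\lambda:=c_1\gamma_k$, \eqref{birth} and \eqref{rate} give $\PP(m(B)=j)\le\frac12\PP(m(B)=j+1)$ whenever $j+1\le\lambda/2$. Hence $\PP(m(B)\le\lambda/4)\le4\cdot2^{-\lambda/4}$.
\end{proof}

Let $n\ge W$, and define $k^*$ by $L_{k^*}\le n<2L_{k^*}$. For $0\le k\le k^*$ and $a\in\Lambda_n$, fix a $k$-cube $B_k(a)\subseteq\Lambda_n$ containing $a$. If $y$ is in the cycle of $x$, let
\[
\Gamma_{x,y}:=\{x,\Pi x,\ldots,\Pi^{j-1}x\},\quad\mbox{where $j\ge1$ is least with }\Pi^jx=y.
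\]
Thus $\Gamma_{x,x}$ is the cycle of $x$. Let $U_k(x,y)$ be the event that $y$ is in the cycle of $x$ and no source in $\Gamma_{x,y}$ is $k$-marked.

\begin{lemma}\label{cut}
For $x,y\in V\subseteq\Lambda_n$ and the $k$-marks,
\[
\EE_V\Bigg[1_{U_k(x,y)}\sum_{a\in\Gamma_{x,y}:\,B_k(a)\subseteq V}\frac{v_k}w(a,\Pi_a)\,m(B_k(a))\Bigg]\le2^{4d}\max(\theta,1/\theta).
\]
\end{lemma}

\begin{proof}
Consider triples $(\xi,a,b)$, where $\xi\in U_k(x,y)$ is a marked permutation with underlying permutation $\pi$, $a$ is as in the sum, and $b\in B_k(a)$ is a marked source. Note that $b\notin\Gamma_{x,y}$. Let $\xi'$ be obtained by exchanging the targets of $a$ and $b$, and marking both new jumps. This changes the number of cycles by one. Since $|a-b|\le L_k$, \eqref{scaling} shows that $v_k(a,z)/v_k(b,z)\in[2^{-2d},2^{2d}]$ for all $z$. So by \eqref{joint},
\[
\frac{\PP(\xi')}{\PP(\xi)}=\theta^{\pm1}\frac{v_k(a,\pi_b)\,v_k(b,\pi_a)}{w'(a,\pi_a)\,v_k(b,\pi_b)}\ge2^{-4d}\min(\theta,1/\theta)\,\frac{v_k}w(a,\pi_a).
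\]
The map $(\xi,a,b)\mapsto\xi'$ is injective. Indeed, if $\pi'$ underlies $\xi'$, then $a$ is the first marked source among $x,\pi'x,(\pi')^2x,\ldots$, and $b$ is the first marked source among $(\pi')^{-1}y,(\pi')^{-2}y,\ldots$. Summing over triples gives the result.
\end{proof}

Put $h_k:=\sum_{a\in\Gamma_{x,y}}(v_k/w)(a,\Pi_a)$. The {\em level} of $\Gamma_{x,y}$ is the least $k\in\{0,\ldots,k^*\}$ with $h_k<1/(2A)$, and is $k^*+1$ if there is none. It depends only on the jumps with source in $\Gamma_{x,y}$.

Every jump has $v_k/w\ge\Phi_{k+1}/(2A)$, and a jump of length at least $2L_k$ has $v_k/w\ge1/(2A)$. So a path of level $k\le k^*$ has fewer than $4^{d(k+1)}$ jumps, all shorter than $2L_k$. With $R_k:=2L_k4^{d(k+1)}$, it follows that
\begin{equation}\label{local}
\mbox{if $\Gamma_{x,y}$ has level at most $k\le k^*$, it has at most $R_k$ points, all within distance $R_k$ of $x$.}
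\end{equation}

\begin{proposition}\label{levels}
There is a constant $C_1$ such that for $W\ge W_0$ and $x,y\in V\subseteq\Lambda_n$:
\begin{enumerate}[$(i)$]
\item If $k\le k^*$ and $V$ contains all points of $\Lambda_n$ within distance $R_k+L_k$ of $x$, then
\[
\PP_V(y\mbox{ is in the cycle of }x,\ \Gamma_{x,y}\mbox{ has level }k)\le C_1/\gamma_k.
\]
\item If $V=\Lambda_n$, then $\PP(U_{k^*}(x,y),\ \Gamma_{x,y}\mbox{ has level }k^*+1)\le C_1/\gamma_{k^*}$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ Call the event $E$. On $E$ we have
\[
2^{-2d}/(2A)\le h_k<1/2.
\]
The lower bound follows from $v_k\ge2^{-2d}v_{k-1}$ if $k\ge1$, and from $\Phi_1\ge2^{-2d}$ if $k=0$. The upper bound shows that, given $\Pi$, the path has no $k$-mark with probability at least $1/2$. So $\PP(E)\le2\PP(E\cap U_k(x,y))$.

Let $G$ be the event that $m(B_k(a))>c\gamma_k$ for all $a\in\Lambda_n$ within distance $R_k$ of $x$. On $E\cap U_k(x,y)\cap G$, the sum in Lemma \ref{cut} is at least $c\gamma_kh_k$, by \eqref{local}. So this event has probability at most $C/\gamma_k$. By Lemma \ref{many},
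\[
\PP(G^c)\le4(2R_k+1)^d2^{-c\gamma_k}\le CW^d2^{Ck}2^{-c\gamma_k}.
\]
By \eqref{gamma}, $W^d\le\gamma_k$, and $Ck\le c\gamma_k/2$ if $W_0$ is large enough. Hence $\PP(G^c)\le C'/\gamma_k$.

$(ii)$ Here $h_{k^*}\ge1/(2A)$ and $n\le R_{k^*}$, so the argument of the previous paragraph applies with $k=k^*$.
\end{proof}

\section{Long cycles}\label{s5}

This section proves Theorem \ref{main}. We first deal with the existence of stationary limits.

\begin{lemma}\label{tight}
Suppose that $\inf_xw(x,x)>0$ and $w(x,y)\le\bar w(y-x)$, where $\sum_z(1+|z|)^\epsilon\bar w(z)<\infty$ for some $\epsilon>0$. Then the shifted permutations are tight, and every stationary limit is a bijection of $\ZZ^d$ with stationary displacements.
\end{lemma}

\begin{proof}
Bound $Z_{\Lambda_n}$ below by the weight of the identity, and bound a sum over permutations by the sum over all maps. This gives $\EE\prod_x(1+|\Pi_x-x|)^\epsilon\le D^N$, with $D$ independent of $n$. By Jensen's inequality, $\EE\log(1+|\Pi_{O_n}-O_n|)$ is bounded in $n$. The same holds for $\Pi^{-1}$. A fixed shift of $O_n$ changes its law by $o(1)$ in total variation. So the shifted permutation and its inverse are jointly tight, and their limits are stationary and inverse to each other.
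\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use the $k^*$-marks. Since $n<2L_{k^*}$, the function $v_{k^*}$ is constant on $\Lambda_n\times\Lambda_n$, so Lemma \ref{marks}$(iii)$ applies. Let $I_1,\ldots,I_m$ be the arcs and $\mathcal L$ their union. Thus $x\notin\mathcal L$ exactly when $U_{k^*}(x,x)$ occurs. Put $\tau_j:=2C_1\sum_{k\ge j}1/\gamma_k$. Then $\tau_j\to0$ and $\tau_0=2C_1\Sigma W^{-d}$, and we take $W_0$ so large that $\tau_0\le1/6$. By Proposition \ref{levels},
\begin{equation}\label{tail}
\PP(U_{k^*}(x,y),\ \Gamma_{x,y}\mbox{ has level at least }j)\le\tau_j\quad\mbox{for }0\le j\le k^*.
\end{equation}

\smallskip\noindent{\em The arcs cover most points.}
Fix $j$, and let $\mathcal S_j$ be the set of points whose cycle has level at most $j$. Let $x_1,\ldots,x_t$ be at mutual distances greater than $2R_j+L_j$. Condition on the cycles of $x_1,\ldots,x_{t-1}$, and suppose that they have level at most $j$. The rest of $\Pi$ has law $\PP_V$, where $V$ is the complement of these cycles. By \eqref{local}, $V$ satisfies the assumption of Proposition \ref{levels}$(i)$ for $x=x_t$ and all $k\le j$. By induction on $t$, $\PP(x_1,\ldots,x_t\in\mathcal S_j)\le\tau_0^t$. Therefore
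\[
\limsup_{n\to\infty}\EE(|\mathcal S_j|/N)^t\le\tau_0^t\quad\mbox{for every }t,
\]
and so $\PP(|\mathcal S_j|>2\tau_0N)\to0$. By \eqref{tail}, the expected number of points in neither $\mathcal L$ nor $\mathcal S_j$ is at most $\tau_jN$. Use Markov's inequality and let $j\to\infty$ to get
\begin{equation}\label{cover}
\PP\big(|\mathcal L|\ge(1-3\tau_0)N\big)\to1.
\end{equation}

\smallskip\noindent{\em The arcs are short.}
If $x$ precedes $y$ on an arc, then $U_{k^*}(x,y)$ occurs. For each $x$, at most $R_j$ points $y$ have $|\Gamma_{x,y}|\le R_j$. By \eqref{local} and \eqref{tail},
\[
\EE\sum_i|I_i|^2\le N+2NR_j+2N^2\tau_j.
\]
Letting $n\to\infty$ and then $j\to\infty$ gives $\EE\sum_i|I_i|^2=o(N^2)$. Since $m\ge|\mathcal L|^2/\sum_i|I_i|^2$, it follows that $m\to\infty$ in probability.

\smallskip\noindent{\em The cycles in $\mathcal L$.}
Let $j_1\ge j_2\ge\cdots$ be the cycle lengths of $\sigma$, with ties ordered uniformly at random. Let $b_1,b_2,\ldots$ be the lengths of the corresponding cycles of $\Pi$. As $\sigma$ is an Ewens permutation, $(j_1/m,j_2/m,\ldots)$ converges in distribution to PD$(\theta)$ \cite{ABT}.

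Condition on the unmarked jumps and on $(j_1,j_2,\ldots)$. By invariance under conjugation, the $h$th cycle of $\sigma$ consists of a uniform set of $j_h$ arcs. So $b_h$ has conditional mean $j_h|\mathcal L|/m$ and conditional variance at most $(j_h/m)\sum_i|I_i|^2$. Summing over $h$,
\[
\EE\sum_h\left(b_h-j_h|\mathcal L|/m\right)^2\le\EE\sum_i|I_i|^2=o(N^2).
\]
Ranking is a contraction in $\ell^2$, and $|\mathcal L|\ge N/2$ with probability tending to one. Hence the ranked sequence of the $b_h/|\mathcal L|$ converges to PD$(\theta)$ in finite-dimensional distributions. These sequences and their limit all have sum $1$, so the convergence holds in $\ell^1$.

\smallskip\noindent{\em Conclusion.}
By this $\ell^1$ convergence, the cycles in $\mathcal L$ of length at most $r_n$ contain $o(N)$ points in probability. By \eqref{local} and \eqref{tail}, the cycles outside $\mathcal L$ of length greater than $r_n$ contain $o(N)$ points in mean. Together with \eqref{cover}, this proves $(i)$ with $C=8C_1\Sigma$, and it proves $(ii)$.

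For $(iii)$, fix $r$. The event that the orbit of the origin returns to it within $r$ steps is open and closed in the product topology. By $(i)$, its probability in any stationary limit is at most $CW^{-d}$. Now let $r\to\infty$.
\end{proof}

\section{Regenerative permutations}\label{s6}

This section proves Theorem \ref{converse}$(i)$. From now on $\theta\ge1$. We reduce to $\theta=1$ by the colouring device familiar from the random-cluster model \cite{CM}. Colour each cycle red with probability $1/\theta$, independently. Given the set $R$ of red points, the restriction of $\Pi$ to $R$ has the law \eqref{model} on $R$ with $\theta=1$. So if an event $E$ depends only on the cycle of a point $x$, then
\begin{equation}\label{colour}
\PP_V(E)=\theta\,\PP_V(E,\ x\mbox{ is red})\le\theta\max_{x\in R\subseteq V}\PP_R^{\theta=1}(E).
\end{equation}

\begin{lemma}\label{onejump}
If $w\ge0$ is symmetric and $w(x,x)=p_0>0$ for all $x$, then $\PP_V(\Pi_x=y)\le\theta\,w(x,y)/p_0$.
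\end{lemma}

\begin{proof}
By \eqref{colour} we may take $\theta=1$, and we may assume $x\ne y$. Let $K$ be the matrix of weights, and $K^{x,y}$ its minor without row $x$ and column $y$. Then $\PP_V(\Pi_x=y)=w(x,y)\per K^{x,y}/\per K$.

Let $K_1$ be $K$ with row $x$ replaced by row $y$, and let $K_2$ be $K$ with row $y$ replaced by row $x$. The Alexandrov--Fenchel inequality for permanents of non-negative matrices \cite{vL} states that $(\per K)^2\ge\per K_1\per K_2$. Expanding along the replaced row gives $\per K_1\ge p_0\per K^{x,y}$ and $\per K_2\ge p_0\per K^{y,x}$. These two lower bounds are equal by symmetry, so $p_0\per K^{x,y}\le\per K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}$(i)$]
Write $Z_n:=Z_{[n]}$. In $[k+n]$, multiply by $t\in[0,1]$ the weights of the jumps between $[k]$ and its complement, and call the partition function $Z(t)$. Then $Z(0)=Z_kZ_n$ and $Z(1)=Z_{k+n}$. The mean number of such jumps is $tZ'(t)/Z(t)$. By Lemma \ref{onejump} it is at most $t\log D$, where $\log D:=\theta\sum_x|x|p(x)/p(0)$. Hence
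\[
Z_kZ_n\le Z_{k+n}\le DZ_kZ_n.
\]
By Fekete's lemma there is $\lambda>0$ such that $u_n:=\lambda^{-n}Z_n$ lies in $[1/D,1]$ for all $n$. Put $u_0:=1$.

Let $\lambda^kf_k$ be the total weight of the permutations of $[k]$ with a single component. Decomposing according to the first component gives $u_n=\sum_{k=1}^nf_ku_{n-k}$. So for $0<z<1$,
\[
0<1-\sum_kf_kz^k=\Big(\sum_nu_nz^n\Big)^{-1}\le D(1-z).
\]
Thus $(f_k)$ is a probability distribution with mean $\mu\le D$. Since $f_1>0$, the renewal theorem \cite[Chapter XIII]{Feller} gives $u_n\to1/\mu$.

Now prescribe the first $j$ components of $\Pi$, with lengths $k_i$ and weights $\lambda^{k_i}q_i$. This event has probability
\[
q_1\cdots q_j\,\frac{u_{n-k_1-\cdots-k_j}}{u_n}\longrightarrow q_1\cdots q_j.
\]
So the limit is a concatenation of independent and identically distributed components, with length distribution $(f_k)$.
\end{proof}

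\section{Recurrent jump distributions}\label{s7}

This section completes the proof of Theorem \ref{converse} by the complex rotation method of McBryan and Spencer \cite{MS}. Assume that $\nu:=\min\widehat p>0$, and note that $\nu\le p(0)\le1$. Write $a\sim b$ if $a$ and $b$ are in the same cycle.

\begin{lemma}\label{rotation}
For $\psi:\ZZ^d\to\mathbb R$, let $D_x:=\sum_yp(x-y)\sinh^2(\psi_x-\psi_y)$. If $\sup_xD_x\le\nu$, then for all finite $V$ and distinct $a,b\in V$,
\[
\PP_V(a\sim b)\le\theta\exp\Big(-2(\psi_a-\psi_b)+6\nu^{-2}\sum_xD_x\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{colour} we may take $\theta=1$. The matrix $K:=(p(x-y))_{x,y\in V}$ satisfies $K\succeq\nu I$. For a matrix $Q$, let $\per_{a,b}Q$ be the permanent of the matrix with rows $a,a$ and $V\setminus\{a,b\}$, and columns $b,b$ and $V\setminus\{a,b\}$. In a permutation with $a\sim b$, reverse the path from $b$ to $a$. This produces a term of $\per_{a,b}K$ with the same weight, and the map is injective. Hence $\PP_V(a\sim b)\le\per_{a,b}K/\per K$.

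Let $Q_{xy}:=e^{\psi_x-\psi_y}K_{xy}$, so that $\det Q=\det K$ and $\per_{a,b}Q=e^{2(\psi_a-\psi_b)}\per_{a,b}K$. Let $Q_+$ and $Q_-$ be the symmetric and antisymmetric parts of $Q$, and let $D$ be the diagonal matrix $(D_x)_{x\in V}$. Since $0\le\cosh t-1\le\frac12\sinh^2t$, we have $-D/2\preceq Q_+-K\preceq D/2$. In particular, $Q_+\succeq\nu I/2$. By the Cauchy--Schwarz inequality, $Q_-^TQ_-\preceq D$. The symmetric part of $Q^{-1}$ is the inverse of
\[
Q^TQ_+^{-1}Q=Q_++Q_-^TQ_+^{-1}Q_-\preceq K+3D/\nu=:\widetilde K.
\]
Thus $\operatorname{Re}\phi^*Q^{-1}\phi\ge\phi^*\widetilde K^{-1}\phi$ for $\phi\in\mathbb C^V$. Wick's formula reads
\[
\per_{a,b}Q=\frac1{\pi^{|V|}\det Q}\int_{\mathbb C^V}e^{-\phi^*Q^{-1}\phi}\,\phi_a^2\,\overline{\phi_b}^{\,2}\prod_{x\ne a,b}|\phi_x|^2\,d\phi.
\]
Take absolute values inside the integral, and apply Wick's formula again to get
\[
\per_{a,b}Q\le\frac{\det\widetilde K}{\det K}\,\per\widetilde K.
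\]
Both $\det\widetilde K/\det K$ and $\per\widetilde K/\per K$ are at most $\exp(3\nu^{-2}\tr D)$. The first bound follows from $K\succeq\nu I$, and the second from $K_{xx}\ge\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}$(ii)$ and $(iii)$]
$(ii)$ By recurrence, there are finitely supported functions $\chi:\ZZ^d\to[0,1]$ with $\chi_0=1$ and $\sum_{x,y}p(x-y)(\chi_x-\chi_y)^2$ arbitrarily small \cite[Chapter 2]{LP}. Given $t>0$, choose $\chi$ so that $\psi_x:=t\chi_{x-a}$ has $\sum_xD_x\le\nu^2$. Then $\PP(a\sim b)\le\theta e^{6-2t}$ whenever $b-a$ is outside the support of $\chi$. So $\sum_{a,b}\PP(a\sim b)=o(N^2)$. This sum is the mean of the sum of the squared cycle lengths, which proves $(ii)$.

$(iii)$ Constants may now depend on $p$ and $\theta$. Translate so that $a=0$, and put $R:=|b|$. For $0<\eta\le1/4$, let
\[
\psi_x:=\eta\Big(\log\frac{1+R}{1+|x|}\Big)_+.
\]
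For $\lambda\ge1$ we have $\sinh^2(\eta\log\lambda)\le C\eta^2\min((\lambda-1)^2,\sqrt\lambda)$. Split the sum over $y$ according to whether $(1+|y|)/(1+|x|)$ is below $1/2$, in $[1/2,2]$, or above $2$. Each part is at most $C\eta^2/(1+|x|)$, and hence so is $D_x$, with a larger $C$. As $\psi$ vanishes outside $[-R,R]$,
\[
\sum_xD_x\le2\sum_{|x|\le R}D_x\le C\eta^2\log(1+R).
\]
For a fixed small $\eta$, Lemma \ref{rotation} therefore gives $\PP(a\sim b)\le\theta(1+|a-b|)^{-\eta}$.

Let $I\subseteq[n]$ be an interval of length $r\ge2$. Let $Y$ be the number of points of $I$ in cycles longer than $r$, and $J$ the number of jumps leaving $I$. Each of these cycles leaves $I$, so there are at most $J$ of them. By the Cauchy--Schwarz inequality, $Y^2\le J\,\#\{(a,b)\in I^2:a\sim b\}$. Lemma \ref{onejump} gives $\EE J\le C\log r$, and so
\[
(\EE Y)^2\le\EE J\sum_{a,b\in I}\PP(a\sim b)\le Cr^{2-\eta}\log r.
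\]
Cover all but at most $r$ points of $[n]$ by disjoint intervals of length $r$. It follows that the cycle of $O_n$ is longer than $r$ with probability at most $Cr^{-\eta/3}+r/n$. Let $n\to\infty$ and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Multiplying $w$ by a constant does not change \eqref{model}. Let $p$ be $w(0,\cdot)$ normalized to have sum $1$. The two monotonicity conditions on $\Phi$ give, as $\xi\downarrow0$ with $W$ fixed,
\[
1-\widehat p(\xi)\le C\sum_xp(x)\min(1,\xi^2x^2)\le C'\xi^{-1}\Phi(1/\xi).
\]
The terms with $1/\xi\le|x|\le2/\xi$ give a lower bound of the same order. By the Chung--Fuchs criterion \cite{Spitzer}, the walk is transient if and only if $\int_0^1\xi\,d\xi/\Phi(1/\xi)<\infty$, which is \eqref{dyson}. In that case Theorem \ref{main} applies.

By convexity, $p(x)=\sum_{j\ge1}c_j(j-|x|)_+$ with $c_j=p(j-1)-2p(j)+p(j+1)>0$. Each function $(j-|x|)_+$ has a non-negative Fourier transform, so $\widehat p\ge c_1>0$. In the recurrent case, Theorem \ref{converse}$(ii)$ therefore applies.
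\end{proof}

\end{document}
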